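\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathsf m}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Continuity of the depinning transition]{Continuity of the depinning transition\\ for elastic interfaces in a random medium}
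\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An elastic interface pushed through a random medium stays pinned until the force $F$ exceeds a critical value $F_c$. Its velocity $v(F)$ is predicted to rise continuously from zero at this point. We prove this for the quenched Edwards--Wilkinson equation on $\Z^d$, in every dimension $d\geq2$ and for bounded disorder of any strength. More precisely, $v(F)\leq C(F-F_c)^\beta$, where $\beta>0$ depends only on $d$. The main tool is a description of the static problem at $F_c$, which shows that the interface is delayed on a positive fraction of all length scales.
\end{abstract}

\maketitle

\section{Introduction and main results}

Domain walls in disordered magnets and other elastic objects in random media do not move under a small force. The onset of motion, called \emph{depinning}, is a basic example of a phase transition out of equilibrium. The physical theory, due to Fisher~\cite{F}, Nattermann, Stepanow, Tang and Leschhorn~\cite{NSTL}, and Narayan and Fisher~\cite{NF}, treats it as a continuous transition with the velocity as order parameter:
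\begin{equation}\label{eq:prediction}
v(F)\approx(F-F_c)^{\beta},\qquad F\downarrow F_c,
\end{equation}
for some $\beta>0$ (see Wiese~\cite{W} for a review). We show that the velocity does vanish at $F_c$, at least as fast as a power.

The model is introduced in Sections~\ref{sec:motivation}--\ref{sec:velocity}. The results are stated in Section~\ref{sec:results} and discussed in Section~\ref{sec:discussion}. Sections~\ref{sec:static}--\ref{sec:motion} contain the proofs.

\subsection{Motivation}\label{sec:motivation}

The interface is the graph of a function $u\colon\Z^d\to\R$. Write $\Delta u_x:=\sum_{y\sim x}(u_y-u_x)$, and let $f_x(h)\geq0$ be the resistance of the medium at height $h$ above the site $x$. The \emph{quenched Edwards--Wilkinson equation} with driving force $F$ is
\begin{equation}\label{eq:model}
\dot u_x=\big(\Delta u_x+F-f_x(u_x)\big)^+,\qquad u_x(0)=0,\qquad x\in\Z^d.
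\end{equation}
The positive part means that the interface never retreats. The case $d=2$ describes a domain wall in a three-dimensional sample.

Rigorous work on equations of this type has mostly concerned small and large forces. Dirr, Dondl and Scheutzow~\cite{DDS} proved pinning at small forces. For large forces, even with unbounded obstacles, Coville, Dirr and Luckhaus~\cite{CDL} proved absence of pinning, and Dondl and Scheutzow~\cite{DS1}, \cite{DS2} proved that the speed is positive. Bodineau and Teixeira~\cite{BT} gave a finite-size criterion for ballistic motion in a class of discrete models. For \emph{periodic} media, Dirr and Yip~\cite{DY} established \eqref{eq:prediction} with $\beta=\frac12$ under a non-degeneracy condition. For \eqref{eq:model} in a random medium we know of no earlier result that excludes a jump of the velocity at $F_c$.

\subsection{Assumptions}\label{sec:assumptions}

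\begin{assumption}[The medium]\label{ass}
The random functions $f_x\colon\R\to\R$, $x\in\Z^d$, are i.i.d. There are finite constants $f_{\max},L_f,\rho$ such that:
\begin{enumerate}
\item $0\leq f_0\leq f_{\max}$, and $f_0$ is $L_f$-Lipschitz;
\item $f_0(\cdot+a)$ has the same law as $f_0$, for every $a\in\R$;
\item $(f_0(h))_{h\leq a}$ and $(f_0(h))_{h\geq a+\rho}$ are independent, for every $a\in\R$.
\end{enumerate}
\end{assumption}

\noindent
An example is $f_0(h)=\max_i\phi(h-h_i)$, where $(h_i)$ is a Poisson process and $\phi\geq0$ is Lipschitz with compact support. The disorder need be neither weak nor strong.

For a deterministic function $\chi$ on $\Z^d$, put $f^\chi_x(h):=f_x(h+\chi_x)$. Then
\begin{equation}\label{eq:tilt}
f^\chi\ \text{has the same law as}\ f.
\end{equation}
Measuring heights from $\chi$ replaces $f$ by $f^\chi$ and $F$ by $F+\Delta\chi$. In law, therefore, bending the interface is the same as shifting the force. This is the \emph{statistical tilt symmetry} of the physics literature~\cite{NF}.

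\subsection{Velocity and critical force}\label{sec:velocity}

Equation \eqref{eq:model} is a Lipschitz differential equation in $\ell^\infty(\Z^d)$. We denote its solution by $u^F(t)=u^F(t;f)$. It is non-decreasing in $t$ and in $F$, and $0\leq u^F(t)\leq F^+t$ (see Lemma~\ref{lem:comp}). The \emph{critical force} and the \emph{velocity} are
\begin{equation}
\begin{split}
F_c&:=\sup\Big\{F\colon\ \sup_t u_x^F(t)<\infty\ \text{for all }x,\ \text{a.s.}\Big\}\in[0,f_{\max}],\\
v(F)&:=\inf\Big\{V\colon\ \limsup_{t\to\infty}u^F_0(t)/t\leq V\ \text{a.s.}\Big\}.
\end{split}
\end{equation}

For $D\subseteq\Z^d$, let $\partial D$ be its outer vertex boundary and $\overline D:=D\cup\partial D$. A function $S\colon\overline D\to\R$ is a \emph{supersolution} in $D$ at force $F$ if
\begin{equation}
\Delta S_x+F-f_x(S_x)\leq0\qquad\forall\,x\in D.
\end{equation}
The interface cannot cross a supersolution. Conversely, if $u^F(t)$ has a finite limit, then this limit is a supersolution. So $F_c$ is also the threshold for the existence of a non-negative supersolution in $\Z^d$.

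Let $D$ be finite and $\phi\colon\partial D\to\R$. We write $\m[D,\phi,F]$ for the smallest supersolution in $D$ at force $F$ that is at least $\phi$ on $\partial D$ (see Section~\ref{sec:notation}). A \emph{box} is a product of integer intervals, and its \emph{size} is the largest number of sites along a side.

\subsection{Main results}\label{sec:results}

\subsubsection{$\bullet$ Traps}

Our first result concerns the static problem at $F_c$. It provides a height scale $W_n$ for each length scale $\ell_n$. Whenever $W_n$ grows quickly, the medium contains, with probability bounded below, a \emph{trap}: a supersolution that lies far below its boundary values on a macroscopic cube.

\begin{theorem}[Traps at the critical force]\label{th:traps}
Let $d\geq2$ and let Assumption~{\rm\ref{ass}} hold. There are constants $K,n_0\in\N$, $\theta\in(0,1)$ and $c,C>0$, depending only on $d$, and numbers $W_n\geq1$, $n\geq0$, with
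\begin{equation}\label{eq:Wgrowth}
2\leq K^{1/4}\leq W_{n+1}/W_n\leq K^2,
\end{equation}
such that the following hold with $\ell_n:=K^n$ and $a_n:=W_n/\ell_n^2$.
\begin{enumerate}
\item\label{it:decay} $a_{n+k}\leq Ce^{-ck}a_n$ for all $n,k\geq0$.
\item\label{it:tight} For every box $D$ of size at most $\ell_n$ and every $\lambda\geq1$,
\[
\bbP\big(\max|\m[D,0,F_c]|>\lambda W_n\big)\leq2/\lambda.
\]
\item\label{it:trap} If $n\geq n_0$ and $W_{n+1}>K^{1/3}W_n$, then there are a box $D$ of size at most $\ell_n$ and a cube $Q\subseteq D$ of size at least $\theta\ell_n$ such that
\[
\bbP\big(\m[D,0,F_c]\leq-\theta W_n\text{ on }Q,\ \ \max|\m[D,0,F_c]|\leq W_n/\theta\big)\geq\theta.
\]
\end{enumerate}
\end{theorem}

\noindent
The proof is in Section~\ref{sec:static}.

\subsubsection{$\bullet$ Continuity}

Our main result is the following.

\begin{theorem}[The depinning transition is continuous]\label{th:main}
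For every $d\geq2$ there is a $\beta=\beta(d)>0$ with the following property. Under Assumption~{\rm\ref{ass}} there is a $C<\infty$ such that
\begin{equation}\label{eq:main}
v(F)\leq C\,(F-F_c)^\beta\qquad\forall\,F\in[F_c,F_c+1].
\end{equation}
In particular, $v(F_c)=\lim_{F\downarrow F_c}v(F)=0$.
\end{theorem}

\noindent
The proof is in Section~\ref{sec:dynamic}. Suppose that the velocity is at most $V$ at some force above $F_c$. By \eqref{eq:tilt}, the same speed limit applies at smaller forces to slightly curved interfaces. A wide region that has been held up by a trap therefore cannot make up the delay. Once every region has met a trap, the speed limit has improved by a fixed factor. This gain is repeated on a positive fraction of all scales.

\subsubsection{$\bullet$ Motion}

One could also place the transition at the force where the velocity becomes positive. We check in Section~\ref{sec:motion} that this is the same force, so that Theorem~\ref{th:main} applies under either definition.

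\begin{proposition}\label{pr:motion}
Let $d\geq2$ and let Assumption~{\rm\ref{ass}} hold. Then $v(F)>0$ for all $F>F_c$.
\end{proposition}

\subsection{Discussion}\label{sec:discussion}

\noindent\textbf{1.}
Our exponent $\beta$ does not depend on the law of the medium, but it is very small. We do not identify the exponent in \eqref{eq:prediction}, which is predicted to be close to $\frac23$ for $d=2$ and equal to $1$ for $d>4$ (see~\cite{W}).

\medskip\noindent\textbf{2.}
The solution of \eqref{eq:model} without the positive part lies below $u^F$, by Lemma~\ref{lem:comp}. Hence it also satisfies \eqref{eq:main}, with $F_c$ the threshold for non-negative supersolutions.

\medskip\noindent\textbf{3.}
The restriction $d\geq2$ comes from Lemma~\ref{lem:two}. A unit force density on a cube of size $\ell$ deforms an interface of size $K\ell$ by $O(\ell^2\log K)$ when $d\geq2$, but by an amount of order $K\ell^2$ when $d=1$. We do not treat $d=1$. Nor do we treat the equation on $\R^d$, where \eqref{eq:tilt} is not exact.

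\medskip\noindent\textbf{4.}
Several of our tools come from elsewhere. The comparison principle is Middleton's no-passing rule~\cite{M}. Section~\ref{sec:static} is close in spirit to the homogenization theory for fully nonlinear elliptic equations of Caffarelli, Souganidis and Wang~\cite{CSW} and Armstrong and Smart~\cite{AS}. We take from it the use of contact points, and the idea of obtaining a rate from a definite decrease of a monotone finite-size quantity. The results of these papers do not apply here, because $f$ oscillates in the unknown $u$. The proof of Lemma~\ref{lem:holder} examines the worst scale, as in Simon~\cite{S}. Section~\ref{sec:motion} is a renormalization of the kind used in~\cite{BT}.

\section{Traps at the critical force: proof of Theorem~\ref{th:traps}}\label{sec:static}

In this section all constants depend only on $d$, unless stated otherwise.

\subsection{Notation}\label{sec:notation}

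For finite $D$, let $\cH_D\phi$ be the harmonic function in $D$ that equals $\phi$ on $\partial D$. Let $G_Dg$ solve $-\Delta G_Dg=g$ in $D$ and vanish outside $D$, and put $\tau_D:=G_D1$.

A site is \emph{central} in a cube $Q$ of size $\ell$ if its $\ell^\infty$-distance to $Q^c$ is at least $\ell/4$. Let $\cQ_\ell$ be the family of translates of $\{1,\dots,\ell\}^d$ by $\lceil\ell/4\rceil\Z^d$. Every site is central in some cube of $\cQ_\ell$, and a box of size $L$ meets at most $C(1+L/\ell)^d$ of these cubes.

We use the following standard estimates for $d\geq2$ (see Lawler and Limic~\cite{LL}).
\begin{enumerate}
\item[(P1)] If $D$ is a box of size at most $\ell$, then $0\leq\tau_D\leq\ell^2$. If $Q$ is a cube of size $\ell$, then $\tau_Q\geq c_1\ell^2$ at its central sites.
\item[(P2)] If $B$ and $Q$ are cubes of sizes $L$ and $\ell\leq L/2$, then $G_B\ind_Q\leq C\ell^2\log(L/\ell)$.
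\item[(P3)] If $x,y$ are central in a cube $B$ of size $L$, then $G_B\ind_{\{y\}}(x)\geq cL^{2-d}$.
\item[(P4)] If $h$ is harmonic in the cube of radius $L$ around $x$ and $|x-y|_\infty\leq L/2$, then $|h(x)-h(y)|\leq CL^{-1}|x-y|_\infty\operatorname{osc}h$.
\end{enumerate}

The function $\cH_D\phi+F\tau_D$ is a supersolution. Every supersolution with boundary values at least $\phi$ lies above $\cH_D\phi+(F-f_{\max})\tau_D$. Since $f_x$ is continuous, the pointwise infimum of these supersolutions is again one. So $\m[D,\phi,F]$ exists, equals $\phi$ on $\partial D$, and is non-decreasing in $\phi$ and in $F$. It has two further properties.

First, if $z=\m[D,\phi,F]$ and $D'\subseteq D$, then
\begin{equation}\label{eq:consistent}
z=\m[D',z,F]\quad\text{on }\overline{D'}.
\end{equation}
Indeed, the right-hand side is at most $z$, and substituting it for $z$ on $D'$ gives a supersolution in $D$.

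Second, if $\Delta\chi$ equals a constant $a$ on $D$, then
\begin{equation}\label{eq:shift}
\m[D,\chi,F](f)=\chi+\m[D,0,F+a](f^\chi).
\end{equation}
In particular, by \eqref{eq:tilt},
\begin{equation}\label{eq:force}
\m[D,0,F']\ \text{has the law of}\ \m[D,0,F]+(F'-F)\tau_D.
\end{equation}

For $\sigma\in\{+,-\}$ put $X^\sigma(D,F):=\max_{\overline D}\sigma\m[D,0,F]\geq0$. We call $X^+$ the \emph{lead} and $X^-$ the \emph{lag}. With $\ell_n=K^n$, for an integer $K\geq2$ to be fixed below, let
\begin{equation}
p_n^\sigma(F,\lambda):=\max_D\,\bbP\big(X^\sigma(D,F)>\lambda\big),
\end{equation}
where $D$ ranges over the boxes of size at most $\ell_n$.

\begin{lemma}[Contact]\label{lem:contact}
Let $D'$ be a box of size at most $\ell_n$, let $\lambda>0$, and let $\chi$ be deterministic with $\Delta\chi=a$ on $D'$. The event
\[
\cE^\sigma(D',\chi,F,\lambda):=\big\{\max\sigma(\m[D',\chi,F]-\chi)>\lambda\big\}
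\]
depends only on $(f_x)_{x\in D'}$ and has probability at most $p_n^\sigma(F+a,\lambda)$. It occurs whenever $z=\m[D,0,F]$, with $D\supseteq D'$, satisfies $\sigma(z-\chi)\leq0$ on $\partial D'$ and $\sigma(z-\chi)>\lambda$ somewhere in $D'$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:shift} and \eqref{eq:tilt}. The second follows from \eqref{eq:consistent} and monotonicity in the boundary values.
\end{proof}

\subsection{A two-scale inequality}

A large deviation in a box forces either one deviation of almost the same size in a smaller box, or two smaller deviations in disjoint boxes.

\begin{lemma}\label{lem:two}
There is a $C_0\geq\max\{1,1/c_1\}$, independent of $K$, such that the following holds. For every box $D$ of size at most $\ell_{n+1}$, all $F$, $\sigma$ and $b\geq0$, and all $\lambda>0$ with $\lambda\geq2b\ell_n^2$,
\begin{multline}\label{eq:two}
\bbP\big(\lambda<X^\sigma(D,F-\sigma b)\leq2\lambda\big)\\
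\leq C_0K^{2d+4}\bigg[p_n^\sigma\Big(F,\frac{\lambda}{C_0\log K}\Big)+p_n^\sigma\Big(F,\frac{\lambda K^{-2}+b\ell_n^2}{C_0}\Big)^2\bigg].
\end{multline}
\end{lemma}

\begin{proof}
Write $\ell=\ell_n$ and $z=\m[D,0,F-\sigma b]$. Let $\cQ$ consist of the cubes of $\cQ_\ell$ that meet $D$, and let $B$ be a cube of size $3K\ell$ containing them. For $Q\in\cQ$ let $Q^*$ be the concentric cube of size $3\ell$. Put
\[
g_0:=\frac{\lambda}{36K^2\ell^2},\qquad g_Q:=g_0+\frac{c\lambda}{\ell^2\log K}\,\ind_{Q^*},\qquad\epsilon:=\tfrac13c_1g_0\ell^2.
\]
By (P1) and (P2), we can choose $c$ so that $0\leq G_Bg\leq\lambda/2$ for $g=g_0$ and for every $g=g_Q$.

Suppose that $\lambda<\max\sigma z\leq2\lambda$. Let $g$ be one of these functions and put $\psi:=G_Bg$. The maximum of $\sigma z-\psi$ over $D$ lies in $[\lambda/2,2\lambda]$. Let it be attained at $x$, and round it up to $M\in\epsilon\Z$. Take $Q'\in\cQ$ in which $x$ is central, and set
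\[
\chi:=M+\cH_{Q'}\psi-b\tau_{Q'},\qquad D':=D\cap Q',\qquad\gamma:=\min_{Q'}g.
\]
Then $\Delta\chi=b$ on $D'$. We claim that $\sigma z\leq\chi$ on $\partial D'$. A site of $\partial D'$ inside $D$ belongs to $\partial Q'$, where $\chi=M+\psi\geq\sigma z$. At a site of $\partial D'$ outside $D$ we have $z=0\leq M-b\ell^2\leq\chi$. Moreover, $\psi-\cH_{Q'}\psi=G_{Q'}g\geq\gamma\tau_{Q'}$, so
\[
\sigma z(x)-\chi(x)\geq c_1(\gamma+b)\ell^2-\epsilon>\tfrac12c_1(\gamma+b)\ell^2.
\]
Apply Lemma~\ref{lem:contact} to $\sigma\chi$. It shows that an event occurs which is determined by $(g,Q',M)$, depends only on $(f_y)_{y\in Q'}$, and has probability at most $p_n^\sigma(F,\frac12c_1(\gamma+b)\ell^2)$.

Use this first with $g=g_0$, and call the resulting cube $Q$. Then use it with $g=g_Q$, and call the resulting cube $Q'$. If $Q'$ meets $Q$, then $Q'\subseteq Q^*$, so that $\gamma\geq c\lambda/(\ell^2\log K)$ for the second event. Otherwise the two events are independent. There are at most $CK^{2d+4}$ choices for the two cubes and the two values of $M$, and \eqref{eq:two} follows.
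\end{proof}

From now on we fix $K$ with $K^{1/12}\geq72\,C_0\log K$, and we put
\[
A:=300(d+3)^2,\qquad\eta:=K^{-3A}.
\]
Define a quantile and a tail scale by
\begin{equation}
\begin{split}
q_n^\sigma(F)&:=\min\{\lambda\geq0\colon\ p_n^\sigma(F,\lambda)\leq\eta\},\\
N_n^\sigma(F)&:=\min\{w\geq1\colon\ p_n^\sigma(F,\lambda)\leq\eta(w/\lambda)^A\ \ \forall\,\lambda\geq w\}.
\end{split}
\end{equation}
Both are non-decreasing in $n$, and $q_n^\sigma\leq N_n^\sigma$. Also,
\begin{equation}\label{eq:tail}
p_n^\sigma(F,\lambda)\leq\big(N_n^\sigma(F)/\lambda\big)^A\qquad\forall\,\lambda>0.
\end{equation}

\begin{corollary}\label{cor:rec}
Write $N=N_n^\sigma(F)$ and $q=q_n^\sigma(F)$. Then
\begin{align}
N_{n+1}^\sigma(F)&\leq\max\{K^{1/4}N,\ K^3q\},\label{eq:R1}\\
N_{n+1}^\sigma\big(F-\sigma C_0N\ell_n^{-2}\big)&\leq K^{1/4}N,\label{eq:R2}\\
N_n^\sigma(F')&\leq2\max\{N,\ |F'-F|\ell_n^2\}\qquad\forall\,F'\in\R.\label{eq:R3}
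\end{align}
\end{corollary}

\begin{proof}
Suppose that $\lambda\geq\max\{K^{1/4}N,2b\ell_n^2\}$ and that $\lambda':=(\lambda K^{-2}+b\ell_n^2)/C_0\geq q$. Then $p_n^\sigma(F,\lambda')\leq\eta\min\{1,(N/\lambda')^A\}$. So the square in \eqref{eq:two} is at most $\eta^2(K^3N/\lambda)^A=\eta(N/\lambda)^A$. The other term is at most $\eta(K^{1/8}N/\lambda)^A$. Summing \eqref{eq:two} over $\lambda,2\lambda,4\lambda,\dots$ gives
\[
p_{n+1}^\sigma(F-\sigma b,\lambda)\leq4C_0K^{2d+4}\,\eta\,(K^{1/8}N/\lambda)^A\leq\eta\,(K^{1/4}N/\lambda)^A.
\]
Take $b=0$ to get \eqref{eq:R1}, and $b=C_0N\ell_n^{-2}$ to get \eqref{eq:R2}. Finally, \eqref{eq:R3} follows from \eqref{eq:force} and (P1).
\end{proof}

\subsection{Finite-size thresholds}

Put
\begin{equation}
\Phi_n:=\inf_F\big\{F+3C_0N_n^-(F)\ell_n^{-2}\big\},\qquad
\Psi_n:=\sup_F\big\{F-3C_0N_n^+(F)\ell_n^{-2}\big\},
\end{equation}
and let $I_n:=[\Psi_n,\Phi_n]$.

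\begin{lemma}\label{lem:thr}
The intervals $I_n$ are non-empty, bounded and decreasing. Moreover,
\begin{gather}
N_n^-(\Phi_n)\leq6(\Phi_n-\Phi_{n+1})\ell_n^2,\label{eq:drop}\\
\frac{|I_n|\ell_n^2}{6C_0}\leq\max_\sigma N_n^\sigma(F)\leq12|I_n|\ell_n^2\qquad\forall\,F\in I_n.\label{eq:width}
\end{gather}
\end{lemma}

\begin{proof}
Let $F<F'$, and apply \eqref{eq:force} at a central site of a cube of size $\ell_n$. Since $2\eta<1$, we get $c_1(F'-F)\ell_n^2\leq N_n^-(F)+N_n^+(F')$. This inequality is trivial for $F'\leq F$. Hence $\Psi_n\leq\Phi_n$, and both are finite.

By \eqref{eq:R2}, $\Phi_{n+1}\leq F+2C_0N_n^-(F)\ell_n^{-2}$ for every $F$. So $\Phi_{n+1}\leq\Phi_n$. Along a minimizing sequence $(F_j)$ for $\Phi_n$, the same bound gives
\[
C_0N_n^-(F_j)\ell_n^{-2}\leq\Phi_n-\Phi_{n+1}+o(1),\qquad|F_j-\Phi_n|\leq3(\Phi_n-\Phi_{n+1})+o(1).
\]
Now \eqref{eq:R3} yields \eqref{eq:drop}. In the same way, $\Psi_{n+1}\geq\Psi_n$ and $N_n^+(\Psi_n)\leq6(\Psi_{n+1}-\Psi_n)\ell_n^2$. Another application of \eqref{eq:R3} gives the upper bound in \eqref{eq:width}. The lower bound is immediate from the definitions of $\Phi_n$ and $\Psi_n$.
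\end{proof}

We can now define the height scales:
\begin{equation}\label{eq:W}
W_0:=12|I_0|,\qquad W_{n+1}:=\max\big\{K^{1/4}W_n,\ 12|I_{n+1}|\ell_{n+1}^2\big\}.
\end{equation}
Then $W_0\geq1$ and \eqref{eq:Wgrowth} holds. The sequence $a_n=W_n/\ell_n^2$ is non-increasing, and $12|I_n|\leq a_n$. By \eqref{eq:width},
\begin{equation}\label{eq:NW}
N_k^\sigma(F)\leq W_k\leq K^{-(n-k)/4}W_n\qquad\forall\,k\leq n,\ F\in I_n.
\end{equation}

Call $n$ \emph{rough} if $W_{n+1}>K^{1/3}W_n$. Let $n$ be rough and $F\in I_n$. The lower bound in \eqref{eq:width} holds for every force, so for some $\sigma$ we have $N_{n+1}^\sigma(F)\geq W_{n+1}/(72C_0)>K^{1/4}W_n$. By \eqref{eq:R1} and \eqref{eq:NW}, this forces $K^3q_n^\sigma(F)>W_n$. Thus
\begin{equation}\label{eq:rough}
n\text{ rough},\ F\in I_n\quad\Longrightarrow\quad\max_\sigma p_n^\sigma(F,K^{-3}W_n)>\eta.
\end{equation}

\subsection{Regularity}

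The next two statements show that a deviation of order $W_n$ is not a thin spike.

\begin{lemma}\label{lem:holder}
Let $F\in I_n$, let $D$ be a box of size at most $\ell_n$, and extend $z=\m[D,0,F]$ by zero to $\Z^d$. Put
\[
[z]:=\max_{x\neq y}|z(x)-z(y)|\,\big(\ell_n/|x-y|_\infty\big)^{1/8}.
\]
Then $\bbP([z]>\lambda W_n)\leq C\lambda^{-A}$ for all $\lambda\geq1$.
\end{lemma}

\begin{proof}
It suffices to bound the probability that $\lambda W_n<[z]\leq2\lambda W_n$. Note that $\max|z|\leq[z]$.

\smallskip\noindent\textbf{1.}
The maximum defining $[z]$ is attained at some $x\in D$ and $y\in\overline D$. Let $k\in\{0,\dots,n\}$ be minimal with $|x-y|_\infty\leq\ell_k$, and put $\omega:=\lambda W_nK^{-(n-k)/8}$. Then $|z(x)-z(y)|\geq\omega/K$, and
\begin{equation}\label{eq:class}
|z|\leq2\omega K^{(n-k)/8},\qquad|z(x')-z(y')|\leq2\omega\big(|x'-y'|_\infty/\ell_k\big)^{1/8}\quad\forall\,x',y'.
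\end{equation}
Let $j$ be a large constant. Take $Q\in\cQ_{\ell_{k+j}}$ in which $x$ is central, and put $D':=D\cap Q$ and $h:=\cH_{D'}z$. The oscillation of $z$ on $\overline Q$ is at most $4\omega K^{j/8}$.

If $Q\subseteq D$, then $h$ is harmonic in $Q$. If not, then $z$ vanishes somewhere in $Q$, so that $|h|\leq4\omega K^{j/8}$. In this case repeated odd reflection in the faces of $\partial D$, where $h$ vanishes, extends $h$ to a harmonic function with the same bound in the cube of radius $\ell_{k+j}/8$ around $x$. In both cases (P4) gives
\[
|h(x)-h(y)|\leq C\omega K^{-7j/8}\leq\omega/(2K),
\]
once $j$ is fixed large enough. Put $\epsilon:=\omega/(16K)$. It follows that $\sigma(z-h)\geq4\epsilon$ at some site of $D'$, for some sign $\sigma$.

\smallskip\noindent\textbf{2.}
The functions on $\overline Q$ that satisfy \eqref{eq:class} have a deterministic $\epsilon$-net in the supremum norm with at most $CK^{(n-k)/8}$ elements. To construct it, split $\overline Q$ into a bounded number of pieces on which such functions oscillate by at most $\epsilon/2$, and round one value on each piece. There are $CK^{(n-k)/8}$ choices on the first piece, and then boundedly many on each of the others.

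Let $\phi$ be an element of the net within $\epsilon$ of $z$, and put $\chi:=\cH_{D'}\phi+\sigma\epsilon$. Then $\sigma(z-\chi)\leq0$ on $\partial D'$, and $\sigma(z-\chi)\geq2\epsilon$ somewhere in $D'$. So $\cE^\sigma(D',\chi,F,\epsilon)$ occurs. The box $D'$ has size at most $\ell_{\min\{k+j,n\}}$. By \eqref{eq:tail} and \eqref{eq:NW}, this event has probability at most $C\lambda^{-A}K^{-A(n-k)/8}$. For each $k$ there are at most $CK^{(d+1)(n-k)}$ choices of $(Q,\phi,\sigma)$. Since $A>8(d+1)$, the sum over $k$ is at most $C\lambda^{-A}$.
\end{proof}

\begin{corollary}\label{cor:wide}
For every $\alpha>0$ there is an $\alpha'\in(0,1)$ such that the following holds. If $F\in I_n$ and $p_n^\sigma(F,\alpha W_n)\geq\alpha$, then there are a box $D$ of size at most $\ell_n$ and a cube $Q\subseteq D$ of size at least $\alpha'\ell_n$ with
\[
\bbP\big(\sigma\m[D,0,F]\geq\alpha'W_n\text{ on }Q,\ \ \max|\m[D,0,F]|\leq W_n/\alpha'\big)\geq\alpha'.
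\]
\end{corollary}

\begin{proof}
Let $D$ attain $p_n^\sigma(F,\alpha W_n)$. Choose $\lambda=\lambda(\alpha)$ with $\bbP([z]>\lambda W_n)\leq\alpha/2$, and partition $\Z^d$ into cubes of size $\lceil(\alpha/2\lambda)^8\ell_n\rceil$. With probability at least $\alpha/2$, we have $|z|\leq\lambda W_n$ everywhere and $\sigma z\geq\alpha W_n/2$ on one of these cubes. Such a cube lies in $D$, so the number of candidates is bounded in terms of $\alpha$.
\end{proof}

\subsection{Lead and lag must balance}

By \eqref{eq:rough}, a rough scale has large leads or large lags. If it has only leads, then they pull the rest of the interface forward, and the threshold can be lowered.

\begin{lemma}\label{lem:balance}
There are $k_0,n_0\in\N$ and $\alpha\in(0,\frac12)$ such that, for every rough $n\geq n_0$ and every $F\in I_n$,
\begin{equation}\label{eq:balance}
p_n^-(F,\alpha W_n)\geq\alpha\qquad\text{or}\qquad\Phi_{n+k_0}\leq F-\alpha a_n.
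\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=\ell_n$ and $W=W_n$, and put
\[
R:=K^{k_0},\qquad J:=\lceil\log R\rceil,\qquad\epsilon:=W/R,\qquad b:=\epsilon/\ell^2.
\]
We first choose $k_0$ large, and then $\alpha\leq\min\{\eta,K^{-3},1/(2R)\}$ small. Suppose that the first alternative in \eqref{eq:balance} fails. Then \eqref{eq:rough} holds with $\sigma=+$. Corollary~\ref{cor:wide} gives a constant $\alpha_1$, independent of $k_0$ and $\alpha$, a box $D_0\subseteq\{1,\dots,\ell\}^d$, and a cube $Q_0\subseteq D_0$ of size $s\geq\alpha_1\ell$, such that
\begin{equation}\label{eq:cap}
\bbP\big(\m[D_0,0,F]\geq\alpha_1W\text{ on }Q_0\big)\geq\alpha_1.
\end{equation}
Choose $n_0$ so that $s\geq100$. We will show that
\begin{equation}\label{eq:goal}
q^-_{n+k_0}(F-b)\leq W.
\end{equation}
This suffices. Indeed, $N_n^-(F-b)\leq2W$ by \eqref{eq:R3}, so iterating \eqref{eq:R1} gives $N^-_{n+k_0}(F-b)\leq K^3R^{1/4}W$. For large $R$ it follows that
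\[
\Phi_{n+k_0}\leq F-a_n/R+3C_0K^3R^{-7/4}a_n\leq F-a_n/(2R).
\]
To prove \eqref{eq:goal}, let $D$ be a box of size at most $R\ell$ and put $z:=\m[D,0,F-b]$.

\smallskip\noindent\textbf{1.}
By \eqref{eq:R1}, $N^-_{n+k_0}(F-b)\leq2R^3W$. So $\bbP(\max(-z)>R^4W)\leq\eta/3$ for large $R$. Suppose from now on that $\max(-z)\in(W,R^4W]$. Let this maximum be attained at $x$, and round it up to $M\in\epsilon\Z$. Then $z+M\geq0$ on $\overline D$, and $z(x)+M\leq\epsilon$.

\smallskip\noindent\textbf{2.}
Partition $\Z^d$ into the cells $a+\{1,\dots,\ell\}^d$, $a\in\ell\Z^d$, and group them into cubic blocks of $J^d$ cells. For a deterministic value of $M$, call the cell with index $a$ \emph{good} if it is disjoint from $D$, or if it is contained in $D$ and
\[
\m[a+D_0,-M,F-b]\geq-M+\tfrac12\alpha_1W\quad\text{on }a+Q_0.
\]
At most $2dJ^{d-1}$ cells of a block meet both $D$ and $D^c$. By \eqref{eq:shift}, \eqref{eq:force} and \eqref{eq:cap}, the other cells are good independently, each with probability at least $\alpha_1$. Take a union bound over the possible values of $M$ and the blocks that meet $D$. For large $R$, outside an event of probability
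\[
CR^{d+5}(1-\alpha_1)^{J^d/2}\leq\eta/3,
\]
the block of $x$ contains a good cell. Let $a$ be its index. By \eqref{eq:consistent},
\begin{equation}\label{eq:lift}
z+M\geq\tfrac12\alpha_1W\quad\text{on }D\cap(a+Q_0).
\end{equation}

\smallskip\noindent\textbf{3.}
Let $B$ be the cube of size $3J\ell$ concentric with the block of $x$, and let $Q_1$ be the set of central sites of $a+Q_0$. Put
\[
\psi:=W\ell^{-2}\big(J^{-3}G_B\ind_{Q_1}-J^{-d-4}\tau_B\big).
\]
By (P1) and (P3), for large $R$,
\[
\psi\leq9W/J<\tfrac12\alpha_1W,\qquad\psi(x)\geq\big(cJ^{-d-1}-9J^{-d-2}\big)W\geq J^{-d-2}W+\epsilon.
\]
So the maximum of $\psi-z-M$ over $D\cap B$ lies in $[J^{-d-2}W,W]$. Let it be attained at $x'$, and round it up to $M'\in\epsilon\Z$. By \eqref{eq:lift}, $x'\notin a+Q_0$. Take $Q'\in\cQ_{\lfloor s/8\rfloor}$ in which $x'$ is central. Then $Q'$ is disjoint from $Q_1$. Put
\[
D':=D\cap B\cap Q',\qquad\gamma:=J^{-d-4}W\ell^{-2}-b>0,\qquad\chi:=\psi+\gamma\tau_{Q'}-M-M'.
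\]
Then $\Delta\chi=b$ on $D'$, and $\gamma\tau_{Q'}\leq M'$. We have $\chi\leq z$ at every $y\in\partial D'$:
\begin{itemize}
\item if $y\in D\cap B$, then $\tau_{Q'}(y)=0$, and we use the definition of $M'$;
\item if $y\in D\setminus B$, then $\psi(y)=0$, so $\chi(y)\leq-M\leq z(y)$;
\item if $y\notin D$, then $\chi(y)\leq\psi(y)-M\leq0=z(y)$.
\end{itemize}
On the other hand, for large $R$,
\[
\chi(x')-z(x')\geq\gamma\tau_{Q'}(x')-\epsilon\geq cJ^{-d-4}W-\epsilon>\epsilon.
\]
Hence $\cE^-(D',\chi,F-b,\epsilon)$ occurs. This event has probability at most $p_n^-(F,\epsilon)\leq p_n^-(F,\alpha W)<\alpha$. The number of choices of $(M,a,M',Q')$ is bounded in terms of $R$. So the union of these events has probability at most $\eta/3$ when $\alpha$ is small. Altogether $\bbP(\max(-z)>W)\leq\eta$, which is \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:traps}}

\noindent\textbf{1.}
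Let $n\geq n_0$. If $n$ is not rough, then $a_{n+1}\leq K^{-5/3}a_n$. If $n$ is rough, apply Lemma~\ref{lem:balance} with $F=\Phi_n$. Under the first alternative, \eqref{eq:tail} gives $N_n^-(\Phi_n)\geq\alpha^2W_n$, and then \eqref{eq:drop} gives $\Phi_n-\Phi_{n+1}\geq\alpha^2a_n/6$. Under either alternative, therefore,
\[
12|I_{n+k_0}|\leq12|I_n|-2\alpha^2a_n\leq(1-2\alpha^2)a_n.
\]
By \eqref{eq:W}, we get $a_{n+k_0}\leq(1-\alpha^2)a_n$ in all cases. Since $a_n$ is non-increasing, this proves part~\eqref{it:decay}.

It follows that the intervals $I_n$ shrink to a point $F_*$. Part~\eqref{it:tight} holds at the force $F_*$, by \eqref{eq:tail} and \eqref{eq:NW}. At $F=F_*$ the second alternative in \eqref{eq:balance} is impossible, so part~\eqref{it:trap} holds at $F_*$ by Corollary~\ref{cor:wide}. It remains to show that $F_*=F_c$.

\smallskip\noindent\textbf{2.}
By Step 1, for every $\epsilon>0$ there is a $C_\epsilon$, which may depend on the medium, such that for all cubes $Q$ of size $r$,
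\begin{equation}\label{eq:subquad}
\bbP\big(\max|\m[Q,0,F_*]|>\epsilon r^2\big)\leq C_\epsilon r^{-c}.
\end{equation}
Let $F>F_*$. By \eqref{eq:force}, $\m[Q,0,F](0)\to\infty$ in probability along growing cubes centred at $0$. A non-negative supersolution in $\Z^d$ would dominate all these functions, so a.s.\ there is none. Thus $F_c\leq F_*$.

\smallskip\noindent\textbf{3.}
Let $F=F_*-2\delta$ with $\delta>0$. Put $P(x):=\delta|x|^2/(2d)$, so that $\Delta P=\delta$, and put $S_Q:=\m[Q,P,F]$. Apply \eqref{eq:shift} with $\chi=P-\delta\tau_Q$, and then \eqref{eq:subquad}. For a cube $Q$ of size $r$, outside an event of probability $O(r^{-c})$,
\begin{equation}\label{eq:patch}
S_Q\leq P\text{ at the central sites of }Q,\qquad S_Q\geq P-2\delta r^2\text{ on }Q.
\end{equation}
Fix $k_1$. For each $k\geq k_1$, select the cubes of $\cQ_{2^k}$ that have a central site with $4d\,2^k\leq|x|_\infty<8d\,2^k$. Select also the cubes of $\cQ_{2^{k_1}}$ that have a central site with $|x|_\infty<4d\,2^{k_1}$. Boundedly many cubes of each size are selected. So \eqref{eq:patch} holds for all of them with probability tending to $1$ as $k_1\to\infty$.

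On this event let $S(x)$ be the minimum of $S_Q(x)$ over the selected cubes $Q\ni x$. Every site is central in a selected cube, so $S\leq P$. Consequently $S\leq S_Q$ on $\overline Q$ for every selected $Q$, and $S$ is a supersolution in $\Z^d$. By \eqref{eq:patch}, $S\geq-2\delta4^{k_1}$. By stationarity, a non-negative supersolution exists with at least the same probability. Hence one exists a.s., and $F_c\geq F_*$. \qed

\section{Continuity of the transition: proof of Theorem~\ref{th:main}}\label{sec:dynamic}

\subsection{Preparation}

\begin{lemma}[Comparison]\label{lem:comp}
Let $D\subseteq\Z^d$. On $D\times[0,T]$, let $u$ and $\bar u$ satisfy the differential equation in \eqref{eq:model} with $\leq$ and $\geq$, respectively. Suppose that $u(0)\leq\bar u(0)$ on $D$, and that $u-\bar u\leq M$ on $\overline D\times[0,T]$ for some $M\in[0,\infty)$.
\begin{enumerate}
\item[(a)] If $u\leq\bar u$ on $\partial D\times[0,T]$, then $u\leq\bar u$ on $D\times[0,T]$.
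\item[(b)] If $x$ is at graph distance at least $k$ from $D^c$, then
\[
u_x(T)-\bar u_x(T)\leq M\big((2d+L_f)T\big)^k/k!.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in D$, the function $w=(u-\bar u)^+$ satisfies
\[
w_x(t)\leq\int_0^t\Big(L_fw_x(s)+\sum_{y\sim x}w_y(s)\Big)\,ds.
\]
Iterating $k$ times gives (b). In case (a) the iteration can be continued indefinitely.
\end{proof}

Write $U^F(r,t):=\max_{|x|_\infty\leq r}u^F_x(t)$. We say that the \emph{speed limit} $\cS(F,r,H,V)$ holds if
\begin{equation}\label{eq:S}
\bbE\exp\big(U^F(r,t)/H\big)\leq\exp(1+Vt/H)\qquad\forall\,t\geq0.
\end{equation}
It then holds at all smaller forces. By the Borel--Cantelli lemma, it implies $v(F)\leq V$.

Tile $\Z^d$ by the cubes of radius $r$ centred at $(2r+1)i$, $i\in\Z^d$. On the cube with index $i$ we have $|x|_\infty\geq r|i|_\infty$. Summing \eqref{eq:S} over these cubes gives, for $\ell\geq r$,
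\begin{equation}\label{eq:spread}
\bbE\exp\Big(\sup_x\Big\{\frac{u^F_x(t)-Vt}{H}-\frac{|x|_\infty^2}{\ell^2}\Big\}\Big)\leq C(\ell/r)^d.
\end{equation}

A speed limit can be verified at a single time, at the price of a small extra force.

\begin{lemma}\label{lem:iterate}
There is a $J_0=J_0(d)>0$ such that the following holds. Let $H\geq\rho+1$, $r\in\N$, $T>0$ and $V\geq0$. If
\begin{equation}\label{eq:onetime}
\bbE\exp\big(U^{F+H/r^2}(r,T)/H\big)\leq\exp(VT/H-J_0),
\end{equation}
then $\cS(F,r,VT+H,V)$ holds.
\end{lemma}

\begin{proof}
Put $P(x):=H|x|^2/(2dr^2)$. Then $\Delta P=H/r^2$, and $P\leq H/2$ when $|x|_\infty\leq r$. Let
\[
Y_k(y):=\sup_x\{u^F_x(kT)-P(x-y)\}.
\]
Its law does not depend on $y$.

Since $u^F$ is non-decreasing in time, the event $\{\lceil Y_k(y)\rceil=j\}$ depends only on the medium at or below the surface $j+P(\cdot-y)$. Put $\chi:=j+\rho+P(\cdot-y)$. On this event, Lemma~\ref{lem:comp}(a) gives
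\[
u^F((k+1)T)\leq\chi+u^{F+H/r^2}(T;f^\chi).
\]
The last term depends only on the medium at or above $\chi$, so it is independent of the event. Summing over $j$, and using \eqref{eq:tilt} and \eqref{eq:onetime}, we obtain
\[
\bbE\exp\Big(\max_{|x-y|_\infty\leq r}u_x^F((k+1)T)/H\Big)\leq e^{3/2+VT/H-J_0}\,\bbE e^{Y_k(0)/H}.
\]
On the tile with index $i$ we have $P\geq H|i|_\infty^2/(2d)$. Define $J_0$ by $e^{J_0}=e^{3/2}\sum_{i\in\Z^d}e^{-|i|_\infty^2/(2d)}$. Summing over the tiles gives $\bbE e^{Y_{k+1}(0)/H}\leq e^{VT/H}\bbE e^{Y_k(0)/H}$, and hence $\bbE e^{Y_k(0)/H}\leq e^{kVT/H}$. Taking $k=\lceil t/T\rceil$, we find
\[
\bbE\exp\big(U^F(r,t)/H\big)\leq\exp\big((Vt+VT+H)/H\big).
\]
Jensen's inequality with the power $H/(VT+H)$ completes the proof.
\end{proof}

\subsection{The gain from one scale}

Let $K,\theta,W_n,a_n$ be as in Theorem~\ref{th:traps}. Call $n$ \emph{flat} if $W_n\leq\ell_n^{1/2}$, and \emph{useful} if it is rough or flat. Put $\kappa:=\theta/(4J_0+8)$.

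\begin{lemma}\label{lem:gain}
There are $\Lambda\geq8$ and $k_2\in\N$, depending only on $d$, and $n_1\in\N$, depending also on the medium, with the following property. Abbreviate
\[
\cS_n(V):=\cS(F_c+\kappa a_n,\ \ell_n,\ \Lambda W_n,\ V).
\]
If $n\geq n_1$ is useful, $n'\leq n-k_2$ and $V\geq\ell_n^{-1/4}$, then $\cS_{n'}(V)$ implies $\cS_n((1-\kappa/\Lambda)V)$.
\end{lemma}

\begin{proof}
The constants $\Lambda$, $k_2$ and $n_1$ are chosen in this order. Write $\ell=\ell_n$ and $W=W_n$, and put
\[
\Gamma:=\tfrac14\theta W,\qquad H:=\kappa W=\frac{\Gamma}{J_0+2},\qquad T:=\frac{\Lambda W}{V},\qquad F:=F_c+2\kappa a_n.
\]
Write $u=u^F$ and $H':=\Lambda W_{n'}$. By \eqref{eq:Wgrowth},
\begin{equation}\label{eq:sep}
W/H'\geq K^{(n-n')/4}/\Lambda,\qquad\text{while}\qquad(\ell/\ell_{n'})^d=K^{d(n-n')}.
\end{equation}

\smallskip\noindent\textbf{1.}
It is enough to prove that
\begin{equation}\label{eq:delay}
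\bbP\big(U^F(\ell,T)>VT-\Gamma\big)\leq\pi_0:=e^{-2J_0-6}.
\end{equation}
Indeed, by \eqref{eq:spread}, Jensen's inequality and \eqref{eq:sep}, for large $k_2$,
\[
\bbE\,e^{2(U^F(\ell,T)-VT)/H}\leq\big(CK^{d(n-n')}\big)^{2H'/H}\leq e^2.
\]
Together with \eqref{eq:delay} and the Cauchy--Schwarz inequality, this gives
\[
\bbE\,e^{(U^F(\ell,T)-VT)/H}\leq e^{-J_0-2}+e\sqrt{\pi_0}\leq e^{-J_0-1}.
\]
This is \eqref{eq:onetime} for the force $F_c+\kappa a_n$, the radius $\ell$ and the speed $V-H/T=(1-\kappa/\Lambda)V$. Lemma~\ref{lem:iterate} then gives the claim.

\smallskip\noindent\textbf{2.}
Suppose that $n$ is flat. For each of the boundedly many cubes $Q\in\cQ_\ell$ that meet $[-\ell,\ell]^d$, put $S_Q:=\m[Q,\Lambda W/4,F]$. By Theorem~\ref{th:traps}\eqref{it:tight} and \eqref{eq:force}, all these functions take values in $[0,\Lambda W/2]$, except with probability at most $C/\Lambda\leq\pi_0$. Now $T\leq\Lambda\ell^{3/4}$. So, for large $n_1$, Lemma~\ref{lem:comp}(b) with $M=FT$ and $k=\lceil\ell/4\rceil$ gives $u(T)\leq\Lambda W/2+1\leq VT-\Gamma$ at all central sites of these cubes. This proves \eqref{eq:delay}.

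\smallskip\noindent\textbf{3.}
From now on $n$ is rough. Fix $y\in\Z^d$, and put $s:=\theta\ell/4$ and $\epsilon:=\Gamma/4$. Translate the pair $Q\subseteq D$ of Theorem~\ref{th:traps}\eqref{it:trap} so that $Q$ contains all $x$ with $|x-y|_\infty\leq s$.

We look for a trap at each of the heights $h_i:=5iW/\theta$, $1\leq i\leq I:=\lfloor\theta\Lambda/5\rfloor$. Let $A_i$ be the event that there is a supersolution $S$ in $D$ at force $F$ with
\[
S=h_i\text{ on }\partial D,\qquad|S-h_i|\leq2W/\theta,\qquad S\leq h_i-3\Gamma\text{ on }Q.
\]
Since $(F-F_c)\ell^2=2H\leq\Gamma$, Theorem~\ref{th:traps}\eqref{it:trap} and \eqref{eq:force} give $\bbP(A_i)\geq\theta$. For large $n_1$ the events $A_i$ depend on slabs that are more than $\rho$ apart, so they are independent.

Put $t_i:=(h_i-2\epsilon)/V\in[0,T]$ and
\[
\chi_i(x):=h_i-3\Gamma+4\Gamma|x-y|^2/s^2,\qquad F':=F+\Delta\chi_i=F+32d\,a_n/\theta.
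\]
By Theorem~\ref{th:traps}\eqref{it:decay}, we have $F'\leq F_c+\kappa a_{n'}$ for large $k_2$. Thus the speed limit $\cS_{n'}(V)$ applies at the force $F'$. Let $B_i$ be the event that
\begin{align}
u_x(t_i)&\leq Vt_i+\epsilon+\epsilon|x-y|_\infty^2/\ell^2&&\text{for all }x\in\Z^d,\label{eq:B1}\\
u^{F'}_x(T-t_i;f^{\chi_i})&\leq V(T-t_i)+2\epsilon&&\text{for }|x-y|_\infty\leq\ell.\label{eq:B2}
\end{align}
For large $k_2$ we have $H'\leq\epsilon$, and \eqref{eq:spread} gives
\begin{equation}\label{eq:Bprob}
\bbP(B_i^c)\leq CK^{d(n-n')}e^{-\epsilon/H'}.
\end{equation}

\smallskip\noindent\textbf{4.}
Suppose that $A_i\cap B_i$ occurs. By \eqref{eq:B1}, $u\leq h_i$ on $\partial D$ up to time $t_i$. Since $S\geq0=u(0)$, Lemma~\ref{lem:comp}(a) gives $u(t_i)\leq S\leq\chi_i$ on $Q$. Outside $Q$ we have $|x-y|>s$, so $\chi_i(x)\geq h_i+\Gamma|x-y|^2/s^2$, and this is at least $u_x(t_i)$ by \eqref{eq:B1}. Thus $u(t_i)\leq\chi_i$ on $\Z^d$. Another comparison and \eqref{eq:B2} show that, for $|x-y|\leq s/2$,
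\[
u_x(T)\leq\chi_i(x)+V(T-t_i)+2\epsilon\leq VT-2\Gamma+4\epsilon=VT-\Gamma.
\]

Cover $[-\ell,\ell]^d$ by $C\theta^{-d}$ such balls. The probability in \eqref{eq:delay} is then at most
\[
C\theta^{-d}\Big((1-\theta)^I+I\max_i\bbP(B_i^c)\Big).
\]
Choose $\Lambda$ so that the first term contributes at most $\pi_0/2$. By \eqref{eq:Bprob} and \eqref{eq:sep}, we can then choose $k_2$ so that the second term does too.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

We first count the useful scales. Put $y_n:=(\log_KW_n-n/2)^+$. By \eqref{eq:Wgrowth}, $y_{n+1}\leq y_n+\frac32$ for all $n$. If $n$ is not useful, then $y_{n+1}\leq y_n-\frac16$ or $y_{n+1}=0$, and in the latter case $n+1$ is useful. So if $N_u$ of the indices $n<N$ are useful, then
\[
N-N_u\leq6y_0+9N_u+(N_u+1).
\]
Hence $N_u\geq(N-6y_0-1)/11$. We can therefore select useful indices $\nu_1<\nu_2<\dots$ such that, with $\nu_0:=n_1$,
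\[
\nu_j-\nu_{j-1}\geq k_2,\qquad\nu_j\leq11k_2j+C'.
\]
Here $C'$ may depend on the medium.

Let $V_0:=\max\{1,F_c+\kappa a_{n_1}\}$ and $V_j:=(1-\kappa/\Lambda)^jV_0$. The property $\cS_{\nu_0}(V_0)$ holds because $u^F(t)\leq F^+t$. Moreover $V_{j-1}\geq2^{-j}\geq\ell_{\nu_j}^{-1/4}$. So Lemma~\ref{lem:gain} gives $\cS_{\nu_j}(V_j)$ for every $j$. Since $a_n\geq\ell_n^{-2}$, we obtain
\[
v\big(F_c+\kappa K^{-22k_2j-2C'}\big)\leq(1-\kappa/\Lambda)^jV_0\qquad\forall\,j\geq1.
\]
The function $v$ is non-decreasing and $v(F)\leq F^+$. This proves \eqref{eq:main} with
\[
\beta=\frac{-\log(1-\kappa/\Lambda)}{22\,k_2\log K},
\]
which depends only on $d$. \qed

\section{Motion above the critical force: proof of Proposition~\ref{pr:motion}}\label{sec:motion}

Fix $F>F_c$ and write $u=u^F$. Constants may now depend on $F$ and on the medium.

\smallskip\noindent\textbf{1.}
Choose $n$ with $F_1:=F_c+2C_0a_n<F$, and put $F_2:=(F_1+F)/2$. Iterate \eqref{eq:R2}, starting from $N_n^-(F_c)\leq W_n$. The forces produced stay below $F_1$, and the lag is non-increasing in the force. So $N_k^-(F_1)\leq C\ell_k^{1/4}$ for all $k$. Let $Q$ be the cube of radius $s$ centred at $0$. By \eqref{eq:force} and \eqref{eq:tail},
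\[
\bbP\big(\m[Q,0,F_2](0)<2\big)\leq Cs^{-A}.
\]
The solution of \eqref{eq:model} in $Q$ with zero boundary values lies below $u$ and below $F\tau_Q$. Its total displacement is thus at most $Cs^{d+2}$. Hence there is a time $t\leq Cs^{d+2}$ at which all its sites have speed at most $F-F_2$. At that time it is a supersolution at force $F_2$. It follows that, for large $t$,
\begin{equation}\label{eq:slow}
\bbP(u_0(t)<2)\leq t^{-A/(d+3)}=t^{-300(d+3)}.
\end{equation}

\smallskip\noindent\textbf{2.}
By Lemma~\ref{lem:comp}(b), the following \emph{lifting rule} holds for large $t$. If $u(t_0)\geq h$ on the cube of radius $t^2$ around $x$, and $u_x(t;f^h)\geq a+1$, then $u_x(t_0+t)\geq h+a$.

Let $r$ be large. By \eqref{eq:slow}, except with probability at most $r^{-26d-80}$,
\begin{equation}\label{eq:unit}
u_x(r^{1/10};f^{ir+j})\geq2\quad\text{for all }|x|_\infty\leq r^4\text{ and all integers }0\leq i,j\leq2r.
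\end{equation}
On this event the interface can be lifted through any of the layers $[ir,(i+1)r]$ in unit steps, in time at most $2r^{11/10}$. Consider the statement
\begin{equation}\label{eq:ballistic}
\bbP\big(u_0(r/w)<r+1\big)\leq r^{-16d-4}.
\end{equation}
By \eqref{eq:unit}, it holds for $w=r^{-1/5}$ and all large $r$.

\smallskip\noindent\textbf{3.}
Suppose that \eqref{eq:ballistic} holds for some large $r$ and some $w\in[r^{-1/5},1]$. Call the layer $i\in\{0,\dots,\lceil\sqrt r\,\rceil\}$ \emph{good} if $u_x(r/w;f^{ir})\geq r+1$ for all $|x|_\infty\leq r^4$. This event has probability at least $1-Cr^{-12d-4}$, and it depends only on the heights in $[ir,ir+Fr/w]$. Layers whose indices differ by at least $r^{1/4}$ are therefore independent. So there are at most $2r^{1/4}$ bad layers, except with probability $Cr^{-24d-7}$.

Lift the interface through each good layer in one step, and through each bad layer in unit steps using \eqref{eq:unit}. The radius of the cube on which the lower bound holds starts at $r^4$ and decreases by at most $r^3$ in total. The time used is at most
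\[
(r^{3/2}+2r)/w+4r^{27/20}\leq r^{3/2}/w',\qquad w':=w/(1+r^{-1/10}).
\]
Thus \eqref{eq:ballistic} holds for $(r^{3/2},w')$.

Start from a large $r_0$ with $w_0=r_0^{-1/5}$. We obtain \eqref{eq:ballistic} for $r_k=r_0^{(3/2)^k}$, with speeds $w_k\geq w_0/2$. By the Borel--Cantelli lemma, $v(F)\geq w_0/2>0$. \qed

\end{document}
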